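# Analytic singularities are bi-Lipschitz algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every real or complex analytic set germ is carried onto an algebraic germ by an ambient subanalytic bi-Lipschitz homeomorphism, with distortion arbitrarily close to 1. We also prove a version on compact sets, with no restriction on the singularities. In contrast, we exhibit an analytic function germ that is not bi-Lipschitz right equivalent to any polynomial or Nash germ. This settles both parts of a question of Bilski, Parusiński and Rond.

## 1. Introduction

Let $\mathbb K=\mathbb R$ or $\mathbb C$. "Analytic" means $\mathbb K$-analytic. A *Nash* map is an analytic map with semialgebraic graph.

### Previous results

Whitney [Wh] showed that an analytic set germ need not be $C^1$ equivalent to an algebraic one. Mostowski [Mo84] proved that it is always homeomorphic to one. Bilski, Parusiński and Rond [BPR] extended this to topological right equivalence of functions.

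The strongest regularity known to me is due to Bilski, Kurdyka, Parusiński and Rond [BKPR]. Their homeomorphism is subanalytic, arc-analytic and tangent to the identity to any given order, and its Jacobian determinant is bounded above and below. Rond [Ro] obtained equations with algebraic coefficients. All these proofs use Zariski equisingularity, which is known to give bi-Lipschitz triviality only in low codimension [PP].

The introduction of [BPR] asks whether "homeomorphism" can be replaced by "bi-Lipschitz homeomorphism", for sets and for functions. Both problems are listed as open in [Pa21, Section 3], where a negative answer is expected for functions.

Global algebraic models are classical for manifolds [Na, St] and for isolated singularities [AK, Le]. For arbitrary singularities I know of no earlier global result, even up to homeomorphism.

### New results

For a map $u$, put $\|u\|=\sup|u|+\operatorname{Lip}u$. For $a,b\in\mathbb K^r$, write $a\sim_\varepsilon b$ if $a_i=e^{\lambda_i}b_i$ with $\lambda_i\in\mathbb K$ and $|\lambda_i|\le\varepsilon$ for all $i$. In particular $a_i=0$ if and only if $b_i=0$.

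**Theorem A.** *Let $f=(f_1,\dots,f_r)$ be an analytic germ at $0\in\mathbb K^n$, let $\varepsilon>0$ and let $k\ge2$. There are a polynomial map $p$ and a germ of subanalytic bi-Lipschitz homeomorphism $h$ of $(\mathbb K^n,0)$ such that, near $0$,*
$$f\circ h\sim_\varepsilon p,\qquad \operatorname{Lip}(h-\mathrm{id})\le\varepsilon,\qquad h(x)-x=O(|x|^k).$$
*In particular, any finite family of analytic set germs is ambient bi-Lipschitz equivalent to a family of algebraic germs.*

Call a compact set $K\subset\mathbb K^n$ *admissible* if $\mathbb K=\mathbb R$, or if $\mathbb K=\mathbb C$ and $K$ is polynomially convex.

**Theorem B.** *Let $f$ be an analytic map to $\mathbb K^r$ defined near an admissible compact set $K$. Let $A\subset K$ be finite, $\varepsilon>0$ and $k\ge2$. There are a Nash map $g$ defined near $K$ and a subanalytic bi-Lipschitz homeomorphism $h$ of $\mathbb K^n$ such that*
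$$f\circ h\sim_\varepsilon g\ \text{ near }K,\qquad \|h-\mathrm{id}\|\le\varepsilon,\qquad h(x)-x=O(|x-a|^k)\ \text{ at each }a\in A.$$
*Moreover, $g$ can be taken arbitrarily $C^k$-close to $f$ on $K$.*

**Corollary C.**

1. *A compact subset of $\mathbb R^n$ defined by finitely many analytic equations on a neighbourhood is bi-Lipschitz homeomorphic to a union of connected components of a real algebraic set.*
2. *Every compact subset of a reduced Stein space has a neighbourhood that is bi-Lipschitz homeomorphic to an open subset of an affine algebraic variety.*

The relation $\sim_\varepsilon$ cannot be replaced by equality.

**Theorem D.** *Over either field, let*
$$f(x,y,t)=3x^4-4tx^3y^2-6x^2y^4+12txy^6+e^ty^8 .$$
*There is no germ of bi-Lipschitz homeomorphism $h$ of $(\mathbb K^3,0)$ such that $f\circ h$ is Nash.*

Unlike those of [BKPR], our homeomorphisms are not claimed to be arc-analytic.

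### Method

We use the idea by which Fichou and Shiota [FS], building on [CRS], approximate an analytic desingularization by a Nash one. They record a geometric structure as finitely many polynomial identities among analytic functions. Néron desingularization places this solution in a smooth Nash family of solutions, in which the structure persists. A stability statement then removes the error of approximation.

Here the structure recorded is a high-order jet along each component of the locus where Lipschitz stability is not yet known. A small perturbation makes this jet generic in an algebraic family, and Néron desingularization then lowers the dimension of the locus.

To keep all maps subanalytic, Section 3 proves a definable isotopy lemma for Lipschitz stratifications. The existence of definable trivializations for these stratifications was left open in the introduction of [HY]. Valette [Va] obtained definable trivializations by a different method, using triangulations.

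## 2. Tools

*Definable* means globally subanalytic, with $\mathbb C=\mathbb R^2$. We use the basic facts of o-minimality [vdD] freely. We also use the Łojasiewicz inequality in this form. Let $\gamma\ge0$ be continuous and definable on a compact set. Let $\varrho$ be definable on $\{\gamma>0\}$ and locally bounded below there by positive constants. Then $\varrho\ge c\gamma^L$ for some $c>0$ and $L\in\mathbb N$.

A map is *negligible* at a point if its Lipschitz constant on the ball of radius $s$ about that point tends to $0$ with $s$. It is *strictly differentiable* there if it is the sum of an $\mathbb R$-linear map and a negligible one. The chain rule and the implicit function theorem hold for strictly differentiable maps.

### The ring of analytic functions

Every admissible compact set has arbitrarily small semialgebraic admissible neighbourhoods: finite unions of cubes, or polynomial polyhedra. So assume $K$ is semialgebraic, and let $R$ be the ring of germs of analytic functions along $K$.

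The ring $R$ is Noetherian [Fr] and regular. Its maximal ideals are those of the points of $K$, and have height $n$. The Jacobian criterion holds [Ma, §30]: if $y_1,\dots,y_c\in\mathfrak p$ form a regular system of parameters of $R_{\mathfrak p}$, then some $c\times c$ minor of $\partial y/\partial x$ is not in $\mathfrak p$.

By Néron–Popescu desingularization [Po], $R$ is a filtered colimit of smooth finitely generated $\mathbb K$-algebras. We use this as in [CRS, Le, FS].

**Lemma 2.1.** *Let $b\in R^q$. There are $\tau\in R^m$, an open semialgebraic set $Z\supset\tau(K)$ in $\mathbb K^m$, and a Nash map $\beta:Z\to\mathbb K^q$ such that $\beta\circ\tau=b$ and $\beta$ satisfies identically every polynomial relation over $\mathbb K$ satisfied by $b$.*

*Proof.* Factor $\mathbb K[b]\to R$ through a smooth algebra, and let $Y\subset\mathbb K^m$ be its manifold of $\mathbb K$-points. This gives an analytic map $\tau$ into $Y$ and a polynomial map $\beta_0:Y\to\mathbb K^q$ that satisfies the relations, with $\beta_0\tau=b$.

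Since the variety is smooth and affine, its tangent bundle has an algebraic complement in the trivial bundle of rank $m$. On this complement, the map $(y,\nu)\mapsto y+\nu$ is injective on the zero section and a local isomorphism along it. So it has a Nash inverse near the compact set $\tau(K)$. This gives a Nash retraction onto $Y$ near $\tau(K)$. Compose it with $\beta_0$. ∎

### Lipschitz stratifications

We use the following theorem. Every algebraic set $V\subset\mathbb K^M$ has a filtration
$$\emptyset=X^{-1}\subset X^0\subset\dots\subset X^{\dim V}=V$$
by closed semialgebraic sets, complex algebraic if $\mathbb K=\mathbb C$, with these properties. Each $S^j=X^j\setminus X^{j-1}$ is empty or a $C^1$ submanifold of dimension $j$ over $\mathbb K$. Let $P_q$ be the orthogonal projection onto $T_qS^j$, and put $\delta_j=\min(1,\operatorname{dist}(\cdot,X^{j-1}))$. For each ball there is a constant $C$ such that:

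* **(L1)** $|P_q-P_{q'}|\le C|q-q'|/\delta_j(q)$ for $q,q'\in S^j$ in the ball.
* **(L2)** Every Lipschitz vector field $v$ on $X^{j-1}$, tangent to the strata and zero outside the ball, extends to a field $\eta$ on $X^j$ tangent to the strata, with $\|\eta\|\le C\|v\|$.

Existence over $\mathbb C$ is due to Mostowski [Mo85]; for the algebraic setting see also [CH, §4.2]. Over $\mathbb R$ see [Pa88] and [HY, Theorem 1]. Property (L1) is a special case of Mostowski's defining inequalities. Property (L2) is his extension property [Pa88, Proposition 1.5], followed by a cutoff.

## 3. A definable isotopy lemma

In this section we regard the ambient space as a real space $\mathbb R^M$. We first need a linear extension operator that preserves definability; compare [Paw].

**Lemma 3.1.** *Let $Y\subset\mathbb R^M$ be closed, definable and nonempty. Lipschitz maps on $Y$ have an extension operator to $\mathbb R^M$ of the form*
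$$Eu(q)=\sum_i\lambda_i(q)\,u(\pi_i(q)),\qquad \operatorname{Lip}Eu\le C\operatorname{Lip}u .$$
*Here the sum is finite, $\lambda_i\ge0$, $\sum\lambda_i=1$, and the maps $\lambda_i$ and $\pi_i:\mathbb R^M\to Y$ are definable, though not necessarily continuous.*

*Proof.* Suppose $Y_1,Y_2$ have such operators $E_1,E_2$, and let $d_i=\operatorname{dist}(\cdot,Y_i)$. Put
$$Eu=E_1u+\frac{d_1}{d_1+d_2}(E_2u-E_1u),$$
with $Eu=u$ on $Y_1\cap Y_2$. We have $|E_2u-E_1u|\le C(d_1+d_2)\operatorname{Lip}u$, and the weight has local Lipschitz constant at most $1/(d_1+d_2)$. So $E$ works for $Y_1\cup Y_2$.

Now use induction on $\dim Y$, the case of a point being trivial. By [Ku], $Y$ is a finite union of sets that are, in suitable linear coordinates, graphs of definable Lipschitz maps over closed sets $D\subset\mathbb R^l$ with $l\le\dim Y$. An operator for $D$ gives one for the graph, by composing with the projection to $\mathbb R^l$. For $D\ne\mathbb R^l$, keep $u$ on $D$, and outside $D$ use the operator of its boundary, which has dimension less than $l$. ∎

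A *family* on a set $X$ is a definable map $X\times B\to\mathbb R^M$, $(q,a)\mapsto H_a(q)$, where $B$ is an open ball about $0$ in a Euclidean space, such that:

* $H_0=\mathrm{id}$;
* all $H_a$ are the identity outside one bounded set;
* $\|H_a-H_b\|\le C|a-b|$.

We allow $B$ to shrink. A *motion* of $X^j$ is a family on $X^j$ with $H_a(S^i)\subset S^i$ for all $i\le j$.

For small $a$, a motion satisfies $H_a(X^j)=X^j$. Indeed, $H_a$ is bi-Lipschitz and has closed image. So $H_a(S^i)$ is closed in $S^i$. It is open by invariance of domain, and meets every component by continuity in $a$.

**Proposition 3.2.** *Let $g$ be a family on $\mathbb R^M$ that restricts to a motion of $X^{j-1}$. Then this motion extends to a motion $H$ of $X^j$ with*
$$P_q\big(H_a(q)-g_a(q)\big)=0\qquad(q\in S^j).$$

*Proof.* Write $Y=X^{j-1}$, $S=S^j$ and $\delta=\delta_j$. Assume $\|g_a-\mathrm{id}\|\le\frac12$. Then $g_a(Y)=Y$, so $\delta(g_aq)\ge\delta(q)/2$.

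Outside a ball we have $g_a=\mathrm{id}$, and there the construction below gives $H_a=\mathrm{id}$. So it suffices to prove the estimates in a fixed larger ball. All constants are independent of $q$.

For $q\in S$, put $S_q=\{p\in S:|P_p-P_q|<\frac12\}$. The map $P_q:S_q\to T_qS$ is a local $C^1$ diffeomorphism. The projection onto $T_pS$ along $(T_qS)^\perp$ is
$$\Pi=P_p\big(\mathrm{id}+P_q(P_p-P_q)\big)^{-1}P_q .$$
It is a bounded Lipschitz function of $(P_q,P_p)$.

*The velocity of a lift.* Let $a(t)$ be a unit-speed segment in $B$, and write $g_t=g_{a(t)}$. Dots denote right derivatives. By o-minimality $\dot g_t$ exists everywhere, and $\|\dot g_t\|\le C$.

The field $\dot g_t\circ g_t^{-1}$ on $Y$ is tangent to the strata. Extend it to $X^j$ by (L2), and then to $\mathbb R^M$. This gives a field $\eta_t$ with $\|\eta_t\|\le C$. No regularity of $\eta_t$ in $t$ is needed. Since $\dot g_t-\eta_t\circ g_t$ is bounded, Lipschitz and zero on $Y$, it is bounded by $C\delta$.

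A *lift* for $q$ is a continuous path $p(t)\in S_q$ with $P_q(p(t)-g_t(q))=0$. It is locally Lipschitz, and $\dot p=\Pi\dot g_t(q)$. Put $e=p-g_t(q)$ and $\mu=\dot g_t(q)-\eta_t(p)$. As $\Pi\eta_t(p)=\eta_t(p)$, we get
$$\dot p=\eta_t(p)+\Pi\mu,\qquad \dot e=(\Pi-\mathrm{id})\mu,\qquad |\mu|\le C(\delta(q)+|e|).\tag{1}$$

*Existence.* Take a radius of $B$ and the maximal lift with $p(0)=q$. By (1) and Gronwall's inequality, if $B$ is small then
$$|e|\le Ct\,\delta(q),\qquad \delta(p)\ge\delta(q)/4 .\tag{2}$$

Fix $t$, and let $\phi_s$ be the flow of $\eta_t$. For small $s>0$ it preserves $S$ near $p=p(t)$, and $\operatorname{Lip}(\phi_s-\mathrm{id})\le Cs$. Taking limits of secants gives $|P_{\phi_s(p)}-P_p|\le Cs$. By (1) and (2),
$$|p(t+s)-\phi_s(p)|\le Cs\,\delta(q)+o(s).$$
So (L1) gives $|P_{p(t+s)}-P_{p(t)}|\le Cs+o(s)$.

It follows that $|P_{p(t)}-P_q|\le Ct\le\frac14$, for $B$ small independently of $q$. The lift has bounded speed and stays in a compact subset of $S_q$. It therefore exists along the whole radius, and this defines $H_a(q)$. Lifts of the radii through a local homeomorphism vary continuously, so $H_a(q)$ is continuous in $a$.

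*Definability.* The set
$$\{(a,p)\in B\times S_q:\ P_q(p-g_a(q))=0\}$$
projects to $B$ by a local homeomorphism. The graph of the continuous section $a\mapsto H_a(q)$ is open and closed in it. Hence this graph is the connected component of $(0,q)$. Components in a definable family are uniformly definable, so $H$ is definable.

*The Lipschitz estimate.* Along any segment in $B$, the path $p(t)=H_{a(t)}(q)$ is a lift. By (2), $|\mu|\le C\delta(q)$ and $\delta(p)\ge\delta(q)/4$. For a second point $q'\in S$, with corresponding $p',\mu',\Pi'$, property (L1) gives
$$|\mu-\mu'|+\delta(q)\,|\Pi-\Pi'|\le C(|q-q'|+|p-p'|).$$
Hence, by (1),
$$|\dot p-\dot p'|\le C(|q-q'|+|p-p'|).\tag{3}$$
This also holds for $q'\in Y$, since then $\dot p'=\eta_t(p')$ and $\delta(q)\le|q-q'|$.

Gronwall's inequality along radii gives $|H_a(q)-H_a(q')|\le C|q-q'|$. Integrating (3) and $|\dot p|\le C$ along arbitrary segments now gives $\|H_a-H_b\|\le C|a-b|$. ∎

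**Corollary 3.3.** *Every motion of a skeleton extends to a motion of $V$.*

*Proof.* Given a motion $H$ of $X^{j-1}$, apply Proposition 3.2 to $g_a=\mathrm{id}+\chi E(H_a-\mathrm{id})$. Here $E$ comes from Lemma 3.1, and $\chi$ is a definable Lipschitz cutoff equal to $1$ on a large ball. Then repeat. ∎

We record one more property of a motion $H$. If $a\mapsto H_a(q_0)$ is $C^1$ near $0$, with derivative $\ell$ at $0$, then
$$(q,a)\mapsto H_a(q)-q-\ell a\quad\text{is negligible at }(q_0,0).\tag{4}$$
Indeed, $H_a(q)-q-H_a(q_0)$ has Lipschitz constant $O(|a|)$ in $q$ and $O(|q-q_0|)$ in $a$.

The next statement is all we need from this section.

**Proposition 3.4.** *Let $V\subsetneq\mathbb K^d\times\mathbb K^c\times\mathbb K$ be algebraic. There is a nonzero polynomial $\Delta$ on $\mathbb K^d$ with the following property. For each bounded $W\subset\{\Delta\ne0\}$ there is one definable map $\theta(w,w',y)\in\mathbb K^c$ such that, for every $w_0\in W$:*

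* *(a) $\theta$ is defined near $(w_0,w_0,0)$, satisfies $\theta(w,w,y)=y$, and $\theta-y$ is negligible at $(w_0,w_0,0)$;*
* *(b) if $\Phi$ is an analytic function germ at $(w_0,0)$ with graph in $V$, and $\varepsilon>0$, then near $(w_0,w_0,0)$*
$$\Phi(w',\theta(w,w',y))\sim_\varepsilon\Phi(w,y).$$

*Proof.* Add the hyperplane $\mathbb K^d\times\mathbb K^c\times0$ to $V$ and take a Lipschitz stratification. Identify $\mathbb K^d$ with $\mathbb K^d\times0\times0$. Choose $\Delta\ne0$ vanishing on the boundaries in $\mathbb K^d$ of all the sets $X^j\cap\mathbb K^d$. Over $\mathbb C$ this is possible because the skeleta are algebraic.

Enlarge $W$ to the intersection of $\{\Delta\neq0\}$ with an open ball. It is then the disjoint union of the open sets $W\cap S^l$, which we can treat separately. So assume $W\subset S^l$.

Let $\rho=\chi\delta_l$, where $\chi$ is a compactly supported definable Lipschitz function, positive on $W$. Apply Proposition 3.2 to $g_a(q)=q+\rho(q)a$, $a\in\mathbb K^d$, and extend the result to a motion $H$ of $V$. By local uniqueness of lifts, $H_a(w_0)=w_0+\rho(w_0)a$ for small $a$. So (4) applies at $w_0$.

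Let $\Phi$ be analytic on a neighbourhood $O$ of $(w_0,0)$, with $\Phi(w_0,0)=0$ and graph $G\subset V$. We claim that $H_a(q)\in G$ for $q\in G$ near $w_0$ and $a$ small.

Let $S$ be the top-dimensional stratum. The set $G\cap S$ is dense in $G$. It is closed in $S\cap(O\times\mathbb K)$, and open there by invariance of domain. For $q\in G\cap S$ near $w_0$ and $a$ small, the path $H_{ta}(q)$, $0\le t\le1$, stays in $S\cap(O\times\mathbb K)$, hence in $G$. The claim follows by continuity.

Let $\alpha(w,y,a)$ and $\beta(w,y,a)$ be the first two components of $H_a(w,y,0)$. The third is zero near $(w_0,0,0)$, by the claim for $\Phi=0$. By (4), the maps $\alpha-w-\rho(w_0)a$ and $\beta-y$ are negligible there.

Let $a(w,w',y)$ be the solution of least norm of $\alpha(w,y,a)=w'$, wherever there is a unique such solution. This definition is definable and does not involve $w_0$. By the implicit function theorem, $a$ is defined and Lipschitz near each $(w_0,w_0,0)$, and $a(w,w,y)=0$. Put $\theta=\beta(w,y,a(w,w',y))$. Then (a) holds.

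If $\Phi(w_0,0)\ne0$, then (b) follows by continuity. Otherwise put $u=(w,y)$ and $u'=(w',\theta)$. We have $H_a(u,0)=(u',0)$, and by the claim $H_a(u,\Phi(u))=(u'',\Phi(u''))$ for some $u''$. Since $\operatorname{Lip}(H_a-\mathrm{id})\le C|a|$,
$$|u''-u'|+|\Phi(u'')-\Phi(u)|\le C|a|\,|\Phi(u)|.$$
As $\Phi$ is Lipschitz, $|\Phi(u')-\Phi(u)|\le C'|a|\,|\Phi(u)|$. Since $a\to0$, this proves (b). ∎

## 4. Stable presentations

Fix $K$, $R$ and $k\ge2$. Neighbourhoods $U$ of $K$ are taken open, bounded and semialgebraic, with the finitely many analytic functions in use defined near $\overline U$. These functions are then definable on $U$.

A *presentation* is a pair $(\varphi,\sigma)$, where $\sigma\in R^m$ and $\varphi:Z\to\mathbb K^r$ is Nash on an open semialgebraic set $Z\supset\sigma(K)$. It presents the map $\varphi\sigma$. Put
$$F(x,v)=\varphi(\sigma(x)+v).$$

**Definition.** An *$\varepsilon$-transport* over $\Omega\subset U$ is a definable map $\Gamma(x,v,v')\in\mathbb K^n$ with the following property. Each point $(x_0,0,0)$ with $x_0\in\Omega$ has a neighbourhood on which $\Gamma$ is defined and Lipschitz, and:

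* **(T1)** $\Gamma(x,v,v)=x$;
* **(T2)** for fixed $v,v'$, the map $x\mapsto\Gamma(x,v,v')-x$ is $(e^\varepsilon-1)$-Lipschitz;
* **(T3)** $F(\Gamma(x,v,v'),v')\sim_\varepsilon F(x,v)$.

The set of all $x_0\in U$ where this holds is open and definable.

For an ideal $I\subset R$, fix generators. Let $\gamma$ be the sum of their absolute values and $\Sigma(I)$ their zero set. A presentation is *$(I,\varepsilon)$-stable* if it has an $\varepsilon$-transport over $U\setminus\Sigma(I)$ for some $U$.

**Lemma 4.1.** *Given $\varepsilon_i$-transports over $\Omega_i$ for $i=1,2$, there is an $\varepsilon$-transport over $\Omega_1\cup\Omega_2$ for every $\varepsilon>\varepsilon_1+\varepsilon_2$.*

*Proof.* We may assume that the $\Omega_i$ are open and definable, and that $\Gamma_i(x,v,v)=x$ for all $(x,v)$. Choose a definable locally Lipschitz function $\lambda:\Omega_1\cup\Omega_2\to[0,1]$ that is $0$ near $\Omega_2\setminus\Omega_1$ and $1$ near $\Omega_1\setminus\Omega_2$. Put
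$$v''=v+\lambda(x)(v'-v),\qquad \Gamma(x,v,v')=\Gamma_2\big(\Gamma_1(x,v,v''),v'',v'\big).$$
Near a point outside $\Omega_i$, the step $\Gamma_i$ is the identity. So $\Gamma$ is defined and Lipschitz near each $(x_0,0,0)$, and (T1) and (T3) hold. The Lipschitz constant in (T2) is at most $e^{\varepsilon_1+\varepsilon_2}-1+O(|v-v'|)$. ∎

The next lemma is a finite determinacy statement relative to $I$.

**Lemma 4.2.** *Let $(\varphi,\sigma)$ be $(I,\varepsilon)$-stable, with $0<\varepsilon<\varepsilon'\le\frac14$. There is $N\ge2$ such that the following holds for every small $U$ and every $\eta>0$ small enough in terms of $U$. Let $\sigma'=\sigma+v_0$, with $v_0$ analytic near $\overline U$ and*
$$|v_0|+|dv_0|\le\eta\,\gamma^{N-1}\quad\text{on }U.\tag{5}$$

* *(a) There is a definable homeomorphism $h$ of $\mathbb K^n$ with $\|h-\mathrm{id}\|\le2\varepsilon$ and $\sup|h-\mathrm{id}|=O(\eta)$ such that, near $K$,*
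$$\varphi\sigma h\sim_\varepsilon\varphi\sigma',\qquad h-\mathrm{id}=O(\gamma^k).$$
* *(b) Every presentation $(\varphi\psi,\sigma_1)$, with $\psi$ Nash and $\psi\sigma_1=\sigma'$, is $(I,\varepsilon')$-stable.*

*Proof.* Write $\Sigma=\Sigma(I)$, and let $\Gamma$ be a transport over $\overline{U_0}\setminus\Sigma$. Let $\varrho(x)$ be the supremum of the $s\in(0,1]$ such that, on the product of the open $s$-balls about $x,0,0$, the map $\Gamma$ is defined, is $1/s$-Lipschitz and satisfies (T1)–(T3).

The function $\varrho$ is definable and locally bounded below on $\overline{U_0}\setminus\Sigma$. So $\varrho\ge c\gamma^L$. Put $N=L+k+1$. For $U\subset U_0$, condition (5) gives
$$|v_0|+|dv_0|\le C\eta\,\varrho\,\gamma^k\quad\text{on }U\setminus\Sigma.\tag{6}$$

(a) Put $h_0(x)=\Gamma(x,v_0(x),0)$ off $\Sigma$, and $h_0(x)=x$ on $\Sigma$. By (6) and (T1), $|h_0-\mathrm{id}|\le C\eta\gamma^k$. Off $\Sigma$, the local Lipschitz constant of $h_0-\mathrm{id}$ is at most $e^\varepsilon-1+C\eta$. Since $h_0-\mathrm{id}$ is continuous and zero on $\Sigma$, the same bound holds along every segment in $U$.

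Let $h=\mathrm{id}+\chi(h_0-\mathrm{id})$, where $0\le\chi\le1$ is a definable Lipschitz cutoff supported in $U$ and equal to $1$ near $K$. For small $\eta$,
$$\|h-\mathrm{id}\|\le e^\varepsilon-1+O(\eta)\le2\varepsilon\le\tfrac12 .$$
So $h$ is a bi-Lipschitz homeomorphism. The relation $\varphi\sigma h\sim_\varepsilon\varphi\sigma'$ is (T3) off $\Sigma$. On $\Sigma$ it holds because $v_0=0$ there.

(b) Put $\tilde v(x,u)=\psi(\sigma_1(x)+u)-\sigma(x)$. The new presentation has $F_1(x,u)=F(x,\tilde v(x,u))$, and $\tilde v(x,0)=v_0(x)$. Let $\Gamma_1(x,u,u')$ be the solution $x'$ nearest to $x$ of
$$x'=\Gamma\big(x,\tilde v(x,u),\tilde v(x',u')\big),$$
wherever there is a unique nearest solution. This map is definable.

Let $x_0\notin\Sigma$ be near $K$. By (6), $|v_0(x_0)|<\varrho(x_0)$. Also, near $(x_0,0)$, the map $\tilde v$ is $C\eta\varrho(x_0)$-Lipschitz in $x$, with $C$ independent of $x_0$ and $\psi$. So the right side is locally a contraction in $x'$.

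Hence $\Gamma_1$ is defined and Lipschitz near $(x_0,0,0)$, and satisfies (T1) and (T3). For fixed $u,u'$, increments $\xi$ of $x$ and $\xi'$ of $x'$ satisfy
$$|\xi'-\xi|\le(e^\varepsilon-1)|\xi|+C\eta(|\xi|+|\xi'|).$$
This gives (T2) with $\varepsilon'$ when $\eta$ is small. ∎

## 5. Shrinking the unstable locus

**Proposition 5.1.** *Let $I\subset R$ be a radical ideal whose minimal primes have positive height. Let $(\varphi,\sigma)$ be $(I,\varepsilon)$-stable, with $0<\varepsilon<\varepsilon'\le\frac14$. Then there are a radical ideal $I'$, an $(I',\varepsilon')$-stable presentation $(\varphi_1,\sigma_1)$ and a definable homeomorphism $h$ of $\mathbb K^n$ such that:*

1. *every prime containing $I'$ strictly contains a minimal prime of $I$;*
2. *$\|h-\mathrm{id}\|\le2\varepsilon$, and near $K$ we have $\varphi\sigma h\sim_\varepsilon\varphi_1\sigma_1$ and $h-\mathrm{id}=O(\gamma^k)$, where $\gamma$ is attached to $I$.*

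*Both $\sup|h-\mathrm{id}|$ and the $C^k$ distance on $K$ from $\varphi\sigma$ to $\varphi_1\sigma_1$ can be made arbitrarily small.*

*Proof.* If $I=R$ there is nothing to do. Otherwise choose $\varepsilon<\varepsilon''<\varepsilon'$, and take $N$ from Lemma 4.2 for $\varepsilon,\varepsilon''$. Below, $t,s,z,y$ are variables, and the corresponding bold letters are ring elements.

**Step 1. An algebraic model for the jet along each component.**

Fix a minimal prime $\mathfrak p$ of $I$, of height $c\ge1$. Choose a regular system of parameters $\mathbf y=(\mathbf y_1,\dots,\mathbf y_c)$ of $R_{\mathfrak p}$, with entries in $\mathfrak p$. Let $\kappa$ be the fraction field of $R/\mathfrak p$.

By Cohen's theorem in characteristic zero, $R_{\mathfrak p}/(\mathbf y)^{N+1}$ has a coefficient field containing $\mathbb K$. This identifies the ring with $\kappa[\mathbf y]/(\mathbf y)^{N+1}$. In it, write
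$$\sigma=\sum_{|\alpha|\le N}c_\alpha\mathbf y^\alpha,\qquad c_\alpha\in\kappa^m .$$

Choose $0\ne b\in R/\mathfrak p$ such that $\mathbf z_\alpha:=bc_\alpha\in(R/\mathfrak p)^m$ for $|\alpha|=N$. Choose a finitely generated subalgebra of $R/\mathfrak p$ whose fraction field contains $b$ and the entries of all $c_\alpha$. Write this field as $\mathbb K(\mathbf t)[\mathbf s]$, where $\mathbf t$ is a transcendence basis with entries in $R/\mathfrak p$ and $\mathbf s$ is a primitive element.

There is a polynomial $Q$ with $Q(\mathbf t,\mathbf s)=0$ and $\partial_sQ(\mathbf t,\mathbf s)\ne0$. There are a polynomial $D(t)\ne0$ and elements $G$ and $G_\alpha$, with entries in $\mathbb K[t,1/D][s]$, such that
$$G(\mathbf t,\mathbf s)=1/b,\qquad G_\alpha(\mathbf t,\mathbf s)=c_\alpha\quad(|\alpha|<N).$$
Define
$$\Psi(t,s,z,y)=\sum_{|\alpha|<N}G_\alpha(t,s)y^\alpha+G(t,s)\sum_{|\alpha|=N}z_\alpha y^\alpha .$$
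Then $\sigma=\Psi(\mathbf t,\mathbf s,\mathbf z,\mathbf y)$ modulo $(\mathbf y)^{N+1}$.

Call a $\mathbb K$-point $(t_0,s_0)$ *ordinary* if $Q$ vanishes there and $D$, $G$, $\partial_sQ$ do not. At such a point, $Q=0$ defines an analytic branch $s=\mathfrak s(t)$. Whenever $\Psi(t_0,s_0,z_0,0)\in Z$, we get an analytic germ at $(t_0,z_0,0)$:
$$\Phi(t,z,y)=\varphi\big(\Psi(t,\mathfrak s(t),z,y)\big).\tag{7}$$

The graphs of all components of all these germs lie in one proper algebraic set $V$. To see this, choose a polynomial $\Xi\ne0$ with $\Xi(\zeta,\varphi_i(\zeta))=0$ on $Z$ for all $i$. For ordinary $(t,s)$, the map $(z,y)\mapsto\Psi$ is onto $\mathbb K^m$. So $\Xi(\Psi,\lambda)$ is a nonzero polynomial in $(z,y,\lambda)$. There are finitely many ordinary points over each $t$. Hence the projection of
$$\{(t,s,z,y,\lambda):\ (t,s)\text{ ordinary},\ \Xi(\Psi,\lambda)=0\}$$
to $(t,z,y,\lambda)$-space has positive codimension. Let $V$ be its Zariski closure.

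Let $\Delta(t,z)$ be given by Proposition 3.4 for $V$, with $w=(t,z)$. Make these choices for every minimal prime $\mathfrak p$.

**Step 2. Making the jets generic.**

Choose $e_{\mathfrak p}\in R\setminus\mathfrak p$ lying in all the other minimal primes of $I$. For constants $u_{\mathfrak p,\alpha}\in\mathbb K^m$, put
$$\sigma'=\sigma+\sum_{\mathfrak p}e_{\mathfrak p}^{N+1}\sum_{|\alpha|=N}u_{\mathfrak p,\alpha}\,\mathbf y_{\mathfrak p}^\alpha .$$
The entries of $e_{\mathfrak p}\mathbf y_{\mathfrak p}$ lie in $I$, so the added terms lie in $I^N$. Thus (5) holds on a fixed small $U$ for all small $u$.

In $R_{\mathfrak p}/(\mathbf y)^{N+1}$, the terms belonging to the other primes vanish. So in that ring
$$\sigma'=\Psi(\mathbf t,\mathbf s,\mathbf z',\mathbf y),\qquad \mathbf z'=\mathbf z+b\,\bar e_{\mathfrak p}^{\,N+1}u_{\mathfrak p},$$
where $\bar e_{\mathfrak p}\ne0$ is the residue class. The entries of $\mathbf z'$ lie in $R/\mathfrak p$.

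Since $\mathbf t$ is algebraically independent, $\Delta(\mathbf t,\mathbf z')$ is a nonzero polynomial in $u_{\mathfrak p}$ over $\kappa$. It cannot vanish at all points of an open set of constants. We may therefore fix arbitrarily small $u$ such that, for every $\mathfrak p$,
$$\Delta(\mathbf t,\mathbf z')\ne0\quad\text{in }\kappa.\tag{8}$$

**Step 3. Néron desingularization.**

Lift $\mathbf t,\mathbf s,\mathbf z'$ from the coefficient field to $R_{\mathfrak p}$, keeping their names. There are identities, with coefficients in $R_{\mathfrak p}$,
$$Q(\mathbf t,\mathbf s)=\sum_{|\beta|=N+1}a_\beta\mathbf y^\beta,\qquad \sigma'-\Psi(\mathbf t,\mathbf s,\mathbf z',\mathbf y)=\sum_{|\beta|=N+1}a'_\beta\mathbf y^\beta.\tag{9}$$
Write the entries of $\mathbf t,\mathbf s,\mathbf z',a_\beta,a'_\beta$ as fractions. Multiply (9) by powers of $D(\mathbf t)$ and of the denominators, and by one further element of $R\setminus\mathfrak p$. It becomes a system of polynomial identities among finitely many elements of $R$.

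Apply Lemma 2.1 to the list of all these elements, including $\sigma'$ and $\mathbf y$, for all $\mathfrak p$ at once. Call the resulting analytic map $\sigma_1$. Let $\psi$ be the part of the Nash map that corresponds to $\sigma'$. Shrink its domain so that it takes values in $Z$, and put $\varphi_1=\varphi\psi$.

Then $\psi\sigma_1=\sigma'$. Lemma 4.2 gives $h$ and shows that $(\varphi_1,\sigma_1)$ is $(I,\varepsilon'')$-stable. Assertion 2 and the smallness assertions follow.

Evaluate the Nash function corresponding to each listed element at $\sigma_1(x)+v$, and form the chosen fractions. This gives definable functions $\hat\sigma,\hat t,\hat s,\hat z,\hat y,\hat a_\beta,\hat a'_\beta$ of $(x,v)$. At $v=0$ they equal $\sigma',\mathbf t,\mathbf s,\mathbf z',\mathbf y,a_\beta,a'_\beta$. The new presentation has $F_1=\varphi\circ\hat\sigma$.

**Step 4. A transport at the general points of each component.**

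Let $\omega_{\mathfrak p}$ be the product of:

* the denominators and the further multiplier of Step 3;
* numerators of $D(\mathbf t)$, $G(\mathbf t,\mathbf s)$, $\partial_sQ(\mathbf t,\mathbf s)$ and $\Delta(\mathbf t,\mathbf z')$;
* a $c\times c$ minor of $\partial\mathbf y/\partial x$ that is not in $\mathfrak p$.

By Step 1 and (8), $\omega_{\mathfrak p}\notin\mathfrak p$. For small $U$, put
$$\Omega_{\mathfrak p}=\{x\in U\cap\Sigma(\mathfrak p):\omega_{\mathfrak p}(x)\ne0\}.$$
At each $x_0\in\Omega_{\mathfrak p}$:

* $\mathbf y(x_0)=0$ and $d\mathbf y(x_0)$ is onto;
* the hatted functions are analytic and satisfy (9) near $(x_0,0)$;
* $(\mathbf t,\mathbf s)(x_0)$ is ordinary;
* $w_0=(\mathbf t,\mathbf z')(x_0)$ satisfies $\Delta(w_0)\ne0$.

The points $w_0$ form a bounded set $W$, because $\mathbf t$ and $\mathbf z'$ agree modulo $\mathfrak p$ with tuples in $R$. Take $\theta$ from Proposition 3.4 for this $W$.

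We first absorb the remainders in (9). Let $s^*(x,v)$ be the root of $Q(\hat t,\cdot)$ nearest to $\hat s$, where this is unique. Near $(x_0,0)$ it equals $\mathfrak s(\hat t)$, and $\hat s-s^*$ is a unit times $Q(\hat t,\hat s)$. So by (9), the entries of
$$\mathcal E=\hat\sigma-\Psi(\hat t,s^*,\hat z,\hat y)$$
lie in $(\hat y)^{N+1}$ in the analytic local ring at $(x_0,0)$. Put
$$z^*_\alpha=\hat z_\alpha+\frac{\mathcal E\ \overline{\hat y^\alpha}}{G(\hat t,s^*)\sum_{|\beta|=N}|\hat y^\beta|^2},$$
with $z^*=\hat z$ where $\hat y=0$. Here the bar is complex conjugation.

Locally the correction is a sum of analytic functions multiplied by functions of $\hat y$ that are positively homogeneous of degree one and smooth off $0$. So it is Lipschitz near $(x_0,0)$. By construction, $\hat\sigma=\Psi(\hat t,s^*,z^*,\hat y)$.

Thus $w=(\hat t,z^*)$ is a single definable map, Lipschitz near each $(x_0,0)$, with $w(x_0,0)=w_0$. Near $(x_0,0)$,
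$$F_1(x,v)=\Phi\big(w(x,v),\hat y(x,v)\big),\tag{10}$$
where $\Phi$ is one of the germs (7).

Let $J=d\mathbf y^*(d\mathbf y\,d\mathbf y^*)^{-1}$ be the standard right inverse of $d\mathbf y$. Define $\Gamma(x,v,v')=x'=x+J(x)\xi$, where $\xi\in\mathbb K^c$ is the solution of least norm, when unique, of
$$\hat y(x',v')=\theta\big(w(x,v),\,w(x',v'),\,\hat y(x,v)\big).\tag{11}$$
This map is definable.

Since $\theta-y$ is negligible and $w$ is Lipschitz, the difference of the two sides of (11) is
$$\hat y(x+J(x)\xi,v')-\hat y(x,v)$$
plus a map negligible at $(x,v,v',\xi)=(x_0,0,0,0)$. It is therefore strictly differentiable there, with $\partial_\xi=\mathrm{id}$ and $\partial_x=0$.

By the implicit function theorem, $\xi$ is defined near $(x_0,0,0)$ and strictly differentiable at that point, with $\partial_x\xi=0$. Also $\xi(x,v,v)=0$. This gives (T1), and (T2) with any positive constant. Equations (10) and (11), with Proposition 3.4(b), give (T3) with any positive constant. So $\Gamma$ is an $\varepsilon_0$-transport over $\Omega_{\mathfrak p}$ for every $\varepsilon_0>0$.

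Finally, use Lemma 4.1 to glue these finitely many transports to the $\varepsilon''$-transport over $U\setminus\Sigma(I)$. The presentation is then $(I',\varepsilon')$-stable for
$$I'=\sqrt{\prod_{\mathfrak p}(\mathfrak p+\omega_{\mathfrak p}R)} .$$
This ideal satisfies assertion 1. ∎

## 6. Proofs of the algebraicity results

**Proof of Theorem B.** Enlarge $K$ so that it is semialgebraic. Let $I_A$ be the ideal of $A$, with $I_\emptyset=R$.

Start with $\sigma_0(x)=(x,f(x))$. For $x$ near a given component of $K$, let the $i$-th component of $\varphi_0(x,\zeta)$ be $0$ if $f_i$ vanishes identically near that component, and $\zeta_i$ otherwise. Then $\varphi_0\sigma_0=f$.

Let $\pi\in R$ be, near each component, the product of the $f_i$ that do not vanish identically there. Put $I_0=\sqrt{\pi R}\cap I_A$. Its minimal primes have positive height. By continuity, $\Gamma(x,v,v')=x$ is a transport off $\Sigma(I_0)$, with any positive constant.

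Fix small numbers $0<\varepsilon_0<\dots<\varepsilon_{n+1}$. Apply Proposition 5.1 $n$ times, putting $I_{j+1}=I_j'\cap I_A$. We obtain $(I_j,\varepsilon_j)$-stable presentations $(\varphi_j,\sigma_j)$ and homeomorphisms $h_j$ with
$$\varphi_j\sigma_jh_j\sim_{\varepsilon_j}\varphi_{j+1}\sigma_{j+1}\quad\text{near }K .$$
By induction, every prime containing $I_j$ either is the ideal of a point of $A$ or has height at least $j+1$. Hence $I_n=I_A$.

Take $N$ from Lemma 4.2 for the last presentation. By the Weierstrass or Oka–Weil theorem and interpolation, there are polynomial maps $\sigma'$ with the same $N$-jets as $\sigma_n$ on $A$ that are arbitrarily $C^N$-close to $\sigma_n$ on a fixed neighbourhood of $K$. Since $\gamma$ is now comparable to the distance to $A$, or to $1$ if $A$ is empty, these satisfy (5). Lemma 4.2(a) gives $h_n$ with
$$\varphi_n\sigma_nh_n\sim_{\varepsilon_n}g:=\varphi_n\sigma'\quad\text{near }K,$$
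and $g$ is Nash.

At each stage, take $h_j$ so close to the identity that it maps $K$ into the neighbourhood where the relation accumulated so far holds. Then $h=h_0\circ\dots\circ h_n$ satisfies $fh\sim_{\varepsilon_0+\dots+\varepsilon_n}g$ near $K$.

Since $\|h_j-\mathrm{id}\|\le2\varepsilon_j$, the required bounds hold when the $\varepsilon_j$ are small. Since $I_j\subset I_A$, each $h_j-\mathrm{id}$ is $O(|x-a|^k)$ at $a\in A$, and so is $h-\mathrm{id}$. Each step changes the presented map arbitrarily little in $C^k$ on $K$. ∎

**Proof of Theorem A.** Theorem B with $K=A=\{0\}$ gives a Nash germ $g$ and a homeomorphism $h$, for an arbitrarily small constant.

We use [BPR, Theorem 5.4], which rests on [BK]: for finitely many Nash germs $g_i$, there are a Nash diffeomorphism germ $\vartheta$ of $(\mathbb K^n,0)$ and analytic units $u_i$ such that the germs $p_i=u_i\cdot(g_i\circ\vartheta)$ are polynomials.

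Composing on the right with the $k$-th Taylor polynomial of $\vartheta^{-1}$ keeps the $p_i$ polynomial. So we may assume $\vartheta(x)=x+O(|x|^k)$. Dividing by constants, we may assume $u_i(0)=1$. Then $h\circ\vartheta$ and $p$ have the required properties near $0$. ∎

**Proof of Corollary C.** We use the Artin–Mazur theorem [BCR, Theorem 8.4.4]. A Nash map $g$ on a connected open semialgebraic set $U$ becomes polynomial under a Nash isomorphism of $U$ onto an open subset of an affine variety. Over $\mathbb C$ the same construction applies: normalize the Zariski closure of the graph. Thus $g^{-1}(0)$ is identified with an open subset of an algebraic set, by a map that is bi-Lipschitz on compact subsets. If $U$ is disconnected, treat its components separately.

For (1), apply Theorem B on a compact neighbourhood of the given set $X$. For small $\varepsilon$, the set $g^{-1}(0)=h^{-1}(X)$ is compact. Its image is compact and open in an algebraic set, so it is a union of components.

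For (2), the compact set has a neighbourhood isomorphic to a closed analytic subset $X$ of a polydisc, and we use the induced metric. Choose a smaller closed polydisc $K$ containing the compact set in its interior. Near $K$, the set $X$ is defined by finitely many functions. Apply Theorem B to them with $\varepsilon$ small, and then the Artin–Mazur theorem. ∎

## 7. Proof of Theorem D

The invariant below adapts the polar invariants of Henry and Parusiński [HP]. We make two of them vary along a transcendental curve, as in Whitney's example.

We have $f=y^8P_t(x/y^2)$, where
$$P_t(\xi)=3\xi^4-4t\xi^3-6\xi^2+12t\xi+e^t,\qquad P_t'(\xi)=12(\xi-t)(\xi^2-1).$$
The critical points $\xi_0=t$, $\xi_1=1$, $\xi_2=-1$ have critical values
$$c_0=e^t+6t^2-t^4,\qquad c_1=e^t-3+8t,\qquad c_2=e^t-3-8t .$$
These are nonzero for small $t$.

For an analytic function $g$ and a set $B$, let $E(g,B)\subset\mathbb K^2$ be the set of limits of
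$$\big(g(p_1)/g(p_0),\ g(p_2)/g(p_0)\big)$$
along sequences of triples in $B$ such that $0\ne g(p_0)\to0$ and, for $i=0,1,2$,
$$|p_i-p_0|=O(|g(p_0)|^{1/4}),\qquad |dg(p_i)|=o(|g(p_0)|^{3/4}).$$

Suppose that $g=f\circ h$ is Nash, with $h$ bi-Lipschitz, and let $B$ be a small ball about $0$. The norm of a differential is the upper limit of difference quotients, so $|dg|$ and $|df|\circ h$ are comparable. Hence
$$E:=E(g,B)=E(f,h(B)).$$
This set is semialgebraic by the Tarski–Seidenberg theorem.

*$E$ contains an arc.* Fix a small $t$, take $p_i=(\xi_iy^2,y,t)$ and let $y\to0$. Then $f(p_i)=c_iy^8$, $|p_i-p_0|=O(|y|^2)$ and $|df(p_i)|=O(|y|^7)$. So $E$ contains
$$\Lambda(t)=(c_1/c_0,\ c_2/c_0).$$
This arc is embedded near $t=0$, because $\Lambda'(0)=(11,-5)$.

*$E$ lies in finitely many arcs.* Take a sequence of triples $p_i=(x_i,y_i,t_i)$ as in the definition of $E(f,h(B))$. We pass to subsequences freely, and assume $t_0\to t$. Put $\rho=|x_0|+|y_0|^2$. Since $f(p_0)=O(\rho^4)$,
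$$\partial_xf(p_0)=12(x_0-t_0y_0^2)(x_0^2-y_0^4)=o(\rho^3).$$
This forces $x_0=O(|y_0|^2)$, and then $x_0/y_0^2$ tends to a critical point of $P_t$. So $f(p_0)/y_0^8$ has a nonzero limit, and $y_0\to0$.

Now $|p_i-p_0|=O(|y_0|^2)$. Hence $y_i/y_0\to1$, $t_i\to t$ and $x_i/y_i^2$ is bounded. The condition on $\partial_xf(p_i)$ shows that $x_i/y_i^2$ also tends to a critical point of $P_t$. So every point of $E$ has the form $(c_j(t)/c_i(t),\,c_l(t)/c_i(t))$.

*The contradiction.* The semialgebraic set $E$ thus has the same real dimension as the arc $\Lambda$ that it contains. By stratification and invariance of domain, some open piece of the arc is open in $E$. After shrinking, this piece is semialgebraic and is the graph of a Nash function. So $c_1/c_0$ and $c_2/c_0$ satisfy a nonzero polynomial relation over $\mathbb K$.

Regard these two ratios as rational functions of independent variables $t$ and $\lambda$, with $\lambda$ in place of $e^t$. Their Jacobian determinant at $(0,1)$ is
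$$\det\begin{pmatrix}8&3\\-8&3\end{pmatrix}=48\ne0,$$
so they are algebraically independent. Since $t$ and $e^t$ are also algebraically independent, no such relation exists. ∎
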